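\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bz}{\mathbf z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Focusing mKdV equation on finite-genus backgrounds]
{Long-time behavior of the focusing mKdV equation on finite-genus backgrounds: resolution or dense orbits}
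\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite-genus backgrounds on which Schwartz perturbations of the focusing modified Korteweg--de Vries equation settle down for large time. The answer depends only on the branch points of the spectral curve. If all of them are purely imaginary, then every perturbed solution stays bounded and approaches the isospectral torus along almost every ray. In the absence of spectral singularities it resolves into finitely many solitons and breathers on that torus. If one branch point is not imaginary, then for a generic perturbation every locally square integrable function occurs as a limit profile along every ray. In particular, the solution is unbounded in every cone. This remains true under any subexponential decay condition, and fails under exponential decay. For the focusing nonlinear Schr\"odinger equation, the second alternative holds on every finite-genus background.
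\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the behavior, as $t\to+\infty$, of real solutions of the focusing modified Korteweg--de Vries (mKdV) equation
\begin{equation}\label{mkdv}
q_t+6q^2q_x+q_{xxx}=0,\qquad x\in\R,\quad t>0,
\end{equation}
with initial data
\begin{equation}\label{data}
q(x,0)=p(x,0)+v(x).
\end{equation}
Here $p$ is a finite-genus algebro-geometric solution and $v$ belongs to the Schwartz space $\cS$. We also treat the same problem for the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
iq_t+q_{xx}+2|q|^2q=0 .
\end{equation}

When the Lax operator is self-adjoint, such problems have been solved by the steepest descent method of Deift and Zhou \cite{DZ}. This was done by Kamvissis and Teschl \cite{KT} for the Toda lattice, by Mikikits-Leitner and Teschl \cite{MT} for the KdV equation, and by Fan, Li, Yang and Zhang \cite{FLYZ} for the defocusing NLS equation. Our starting point is the work of Fan, Li and Yang \cite{FLY} on \eqref{mkdv} with $q$ purely imaginary, which is the defocusing case. For compactly supported $v$, under a genericity assumption, they show that the leading term in each region is a phase-shifted copy of the background, and they compute the corrections.

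In the focusing case the Lax operator is not self-adjoint, and the background may be modulationally unstable. Linear stability has been analyzed in low genus \cite{DN,DS,LS}. For example, the dnoidal waves of \eqref{mkdv} are stable and the cnoidal waves are not. On the nonlinear level, Grava and Minakov \cite{GM} studied \eqref{mkdv} with step-like constant backgrounds, and Ma and Fan \cite{MF1,MF2} gave Painlev\'e-type formulas on finite-genus backgrounds. For the plane wave of \eqref{nls}, Biondini and Mantzavinos \cite{BM} found a modulated elliptic wave inside a cone and the plane wave outside it; see also \cite{BLM}. Their analysis needs enough decay to continue the reflection coefficient analytically. Whether this picture survives slower decay is asked in \cite{BLMT}. Grava, Jenkins, Zhang and Zhang \cite{GJZZ} point out that the long-time fate of unstable perturbations is unknown already for elliptic backgrounds.

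We ask on which focusing backgrounds the leading-order picture of \cite{FLY} holds for Schwartz perturbations, and what replaces it on the others. The following terms are used to state the answer.

\begin{definition}\label{def:main}
Let $p$ be a finite-genus solution with spectral curve $w^2=P(z)$ and isospectral torus $\cT$ (Definition~\ref{def:fg}).
\begin{itemize}
\item For \eqref{mkdv}, we call $p$ \emph{stable} if all roots of $P$ are purely imaginary, and \emph{unstable} otherwise. For \eqref{nls}, every $p$ is called unstable.
\item A function $u$ is a \emph{limit profile of speed} $\xi\in[-\infty,\infty]$ if there are $t_n\to\infty$ and $x_n$ such that
\[
x_n/t_n\to\xi,\qquad q(x_n+\cdot\,,t_n)\to u\quad\text{in }L^2_{\rm loc}(\R).
\]
The set of these profiles is denoted by $\mathcal L_\xi(v)$.
\item Fix a continuous function $\varpi\ge0$ with $\varpi(x)=o(|x|)$ as $|x|\to\infty$. Let $\cX$ be the Fr\'echet space of smooth functions $v$ with
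\[
\sup_x\, e^{\varpi(x)}(1+|x|)^j|v^{(l)}(x)|<\infty\qquad\text{for all }j,l\ge0 .
\]
The choice $\varpi=0$ gives $\cX=\cS$.
\end{itemize}
For \eqref{mkdv}, the spaces $\cS$, $\cX$ and $L^2_{\rm loc}$ consist of real functions.
\end{definition}

\subsection{Main results}
Eigenvalues and spectral singularities are the nonreal and real zeros of the Wronskian of the Jost functions (Section~\ref{sec:jost}). On a stable background each of them has a speed, given by \eqref{speed}.

\begin{theorem}\label{thm:main}
Let $p$ be a finite-genus solution of \eqref{mkdv}. For every $v\in\cS$, the problem \eqref{mkdv}--\eqref{data} has a unique global solution with $q-p\in C([0,\infty);\cS)$.
\begin{itemize}
\item[(A)] {\rm Stable backgrounds.} Let $p$ be stable and let $v\in\cS$ be arbitrary. Then $q$ and all its $x$-derivatives are bounded on $\R\times[0,\infty)$. The speeds of the eigenvalues and spectral singularities form a compact set $\mathcal V\subset\R$ of measure zero, and
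\begin{equation}\label{A}
\mathcal L_\xi(v)\subset\cT\qquad\text{for every }\xi\in[-\infty,\infty]\setminus\mathcal V .
\end{equation}
If there are no spectral singularities, then $\mathcal V$ is finite. Each profile of speed $\xi\in\mathcal V$ is then obtained from an element of $\cT$ by finitely many Darboux steps at the eigenvalues of speed $\xi$.
\item[(B)] {\rm Unstable backgrounds.} Let $p$ be unstable. Then for all $v$ in a dense $G_\delta$ subset of $\cX$,
\begin{equation}\label{B}
\mathcal L_\xi(v)=L^2_{\rm loc}(\R)\qquad\text{for every }\xi\in\R .
\end{equation}
In particular, $q$ is unbounded in every cone $\xi_1t<x<\xi_2t$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:nls}
For \eqref{nls}, global existence and conclusion {\rm(B)} hold on every finite-genus background.
\end{theorem}

\begin{remark}
By compactness, \eqref{A} is a uniform statement. For any $R$ and $l$, the distance in $C^l[-R,R]$ from $q(x+\cdot\,,t)$ to $\cT$ tends to zero, uniformly for $x/t$ outside a neighborhood of $\mathcal V$. This includes the transition regions. We do not obtain rates or a formula for the phase shift.

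In (B) a single solution, whose initial perturbation may be arbitrarily small, displays all profiles along all rays. The condition $\varpi=o(|x|)$ cannot be relaxed to $\varpi=a|x|$ for any $a>0$; see Remark~\ref{rem:exp}.
\end{remark}

\begin{remark}
The main difficulty in (A) is the absence of the a priori bounds that self-adjointness provides. We use the fact that the imaginary part of the Green matrix still has a sign on each imaginary band, and combine it with unitarity on the real axis. The limits are then shown to be reflectionless. That last step is in the spirit of Remling's theorem \cite{Rem} and of Kotani's version for the KdV flow \cite{Kot}.

The main difficulty in (B) is that a prescribed profile must be planted inside the cone where an earlier perturbation has already grown, and where no asymptotic formula is available to us. We show that the transfer matrix grows exponentially on part of the spectrum along every ray but at most one. Darboux transformations at those points can be made exponentially small at $t=0$, and at a later time they generate a dense set of profiles.
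\end{remark}

Section~\ref{sec2} introduces the background, identifies the stable curves, and collects facts on Jost functions and Darboux transformations. Section~\ref{sec3} proves global existence and a cut-off lemma. Stable and unstable backgrounds are analyzed in Sections~\ref{sec4} and~\ref{sec5}, and the theorems are proved in Section~\ref{sec6}. The density of Darboux transforms is established in Appendix~\ref{app}.

\subsection{Notation}
\begin{itemize}
\item $\sigma_3=\operatorname{diag}(1,-1)$, and $\|\cdot\|$ is the Euclidean or operator norm. For $A\in SL_2(\C)$ we have $\|A^{-1}\|=\|A\|\ge1$. For $a\in\C^2$ we put $a^\dagger=(-\bar a_2,\bar a_1)^T$.
\item $\C^+$ is the upper half-plane and $\Omega_\rho=\{z\in\C^+:|z|>\rho\}$. We write $a\asymp b$ if $a/b$ lies between two positive constants.
\item We use the following fact \cite[Theorems 3.2.12 and 3.2.13]{Hor}. A locally uniformly bounded sequence of subharmonic functions has a subsequence that converges in $L^1_{\rm loc}$ to a subharmonic function. The convergence then also holds in $L^1$ of arclength on each compact smooth arc.
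\end{itemize}

\section{Algebro-geometric solutions and Jost functions}\label{sec2}

\subsection{Lax pair}
Both equations are compatibility conditions of
\begin{equation}\label{lax}
\psi_x=U\psi,\quad \psi_t=V\psi,\qquad U=-iz\sigma_3+Q,\quad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},
\end{equation}
where
\[
V=\begin{cases}
4z^2U+2iz\sigma_3(Q_x-Q^2)+[Q_x,Q]+2Q^3-Q_{xx},&\text{mKdV},\\
2zU+i\sigma_3(Q_x-Q^2),&\text{NLS}.
\end{cases}
\]
The commutator vanishes for real $q$. We keep it because complex potentials occur at intermediate Darboux steps. Put $\theta(z;x,t)=zx+4z^3t$ for mKdV and $\theta(z;x,t)=zx+2z^2t$ for NLS.

The \emph{transfer matrix} $F(z;x,t)$ is the solution of \eqref{lax} that equals $I$ at a base point $(x_0,0)$. We take $x_0=0$ unless stated otherwise. It is entire in $z$, has determinant one, and is unitary for real $z$. If $\psi$ solves \eqref{lax} at $z$, then $\psi^\dagger$ solves it at $\bar z$. For real solutions of \eqref{mkdv}, $\bar\psi$ solves it at $-\bar z$. Finally,
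\begin{equation}\label{lognorm}
\partial_x\log\|\psi\|=\Im z\;\frac{|\psi_1|^2-|\psi_2|^2}{\|\psi\|^2}.
\end{equation}

\subsection{The algebro-geometric solution}
We use the algebraic description of finite-genus solutions. The theta function formulas can be found in \cite{BBEIM,GH}.

\begin{definition}\label{def:fg}
Let $P$ be a monic polynomial of degree $2g+2$, $g\ge0$, which has simple roots and is positive on $\R$. Let $\mathcal N$ be the set of traceless matrix polynomials $N(z)=\sigma_3z^{g+1}+\cdots$ that are Hermitian on $\R$ and satisfy $N^2=PI$. A solution $p$ has \emph{finite genus} if, with $q=p$, the equations
\begin{equation}\label{N}
N_x=[U,N],\qquad N_t=[V,N]
\end{equation}
have a solution with values in $\mathcal N$. For \eqref{mkdv} we also impose the reality condition $\overline{N(-\bar z)}=(-1)^{g+1}N(z)$. The \emph{isospectral torus} $\cT$ is the set of potentials on $\R$ for which the first equation in \eqref{N} has a solution with values in $\mathcal N$.
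\end{definition}

The set $\mathcal N$ is compact, because $\|N\|^2=P$ on $\R$. By \eqref{N}, $iQ$ is the off-diagonal part of the coefficient of $z^g$ in $N$. So the first equation in \eqref{N} is a polynomial differential equation on $\mathcal N$, and $p$ is bounded with all its derivatives.

Let $\cR$ be the compact surface $w^2=P(z)$. We write $\bz=(z,w)$ and $\bz^*=(z,-w)$, and denote by $\infty_\pm$ the points where $w\sim\pm z^{g+1}$. Since $P$ has simple roots, $N(z)$ never vanishes. Hence
\[
\ell_N(\bz)=\ker(N(z)-w)
\]
is a line that depends holomorphically on $\bz\in\cR$ and continuously on $N\in\mathcal N$. For bounded $z$, the angle between $\ell_N(\bz)$ and $\ell_N(\bz^*)$ is comparable to $|w|$.

There are unique real harmonic functions $\kappa,\gamma$ on $\cR\setminus\{\infty_\pm\}$, odd under $\bz\mapsto\bz^*$, such that $\kappa-\Im z$ and $\gamma-\Im\theta(z;0,1)$ are bounded near $\infty_+$. Locally $\kappa=\Im k$ and $\gamma=\Im\omega$, where $k$ and $\omega$ are Abelian integrals with real periods. By uniqueness, $\kappa$ and $\gamma$ are odd under $(z,w)\mapsto(\bar z,\bar w)$, so they vanish over $\R$. Near $\infty_+$ we take $k=z+O(z^{-1})$ and $\omega=\theta(z;0,1)+O(z^{-1})$.

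Line bundles on noncompact Riemann surfaces are trivial. We may therefore fix a holomorphic section $e(\bz)\ne0$ of $\ell_{N(0,0)}$ near the part of $\cR$ over $\overline{\C^+}\cup\{\infty\}$. The \emph{Floquet solution} is $\psi^p(\bz;x,t)=F^p(z;x,t)e(\bz)$, where $F^p$ is the transfer matrix of $p$.

\begin{lemma}\label{lem:floq}
Uniformly in $\bz$, $x$ and $t$, we have $\|\psi^p(\bz;x,t)\|\asymp e^{\kappa(\bz)x+\gamma(\bz)t}$.
\end{lemma}

\begin{proof}
Let $e_0,e_1$ be local nonvanishing sections of $\ell_{N(0,0)}$ and $\ell_{N(x,t)}$. Then $F^pe_0=fe_1$ with $f$ holomorphic and nonzero. The function
\[
\lambda=\log\frac{\|F^pe_0\|}{\|e_0\|}=\log|f|+\log\|e_1\|-\log\|e_0\|
\]
does not depend on the sections. Near $\infty_+$, normalize the first components of the sections to be one. Then $f=e^{-i\theta}(1+O(z^{-1}))$, which is the usual behavior of the Baker--Akhiezer function \cite{BBEIM,GH}. The point $\infty_-$ is symmetric. Thus $\lambda-\kappa x-\gamma t$ is smooth on $\cR$ and vanishes at $\infty_\pm$. Its Laplacian is bounded independently of $(x,t)$, because $\mathcal N$ is compact. Hence the function itself is uniformly bounded.
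\end{proof}

The nonreal spectrum of the background and its complement are
\[
\Sigma=\{z\in\C^+:\kappa=0\},\qquad \cD=\C^+\setminus\Sigma .
\]
The set $\Sigma$ is bounded and is a finite union of analytic arcs. Each root of $P$ in $\C^+$ is an endpoint of such an arc. A point of $\Sigma$ is \emph{regular} if $P\ne0$ and $dk\ne0$ there. By the maximum principle $\cD$ has no bounded component, so it is connected. We regard $\bz,w,\kappa,\gamma$ as functions on $\cD$ by choosing the sheet on which $\kappa>0$.

\subsection{Phase analysis}
For $z\in\Sigma$, squares of Floquet solutions solve the linearized equation. They are bounded in $x$ and have growth rates $\pm2\gamma$ in $t$. The next result therefore explains the terminology of Definition~\ref{def:main}.

\begin{proposition}\label{prop:class}
The function $\gamma$ vanishes on all of $\Sigma$ if and only if $p$ is stable. In the stable case the following also hold.
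\begin{itemize}
\item[(i)] $\Sigma$ is a finite union of disjoint segments of $i\R$, called bands. Their endpoints are roots of $P$ and possibly $0$. On the bands, $\overline{\ell_N(\bz)}=\ell_N(\bz^*)$ for $N=N(x,t)$.
\item[(ii)] The speed
\begin{equation}\label{speed}
\fs(z)=-\gamma/\kappa
\end{equation}
extends continuously to $\overline{\C^+}$. On $\Sigma\cup\R$ it equals the nonconstant rational function $-d\omega/dk$.
\end{itemize}
\end{proposition}

\begin{proof}
The differentials $dk$ and $d\omega$ are real polynomials in $z$ times $dz/w$. Hence
\[
f_1=\frac{d\omega}{dk},\qquad f_2=\Big(\frac{dk}{df_1}\Big)^2
\]
are rational functions of $z$ with real coefficients. At infinity, $f_1\sim12z^2$ for mKdV and $f_1\sim4z$ for NLS. By L\"uroth's theorem, $\C(f_1,f_2)=\C(y)$ for some rational function $y(z)$. The quadratic differential $dk^2=f_2\,df_1^2$ is thus the pullback under $y$ of a rational quadratic differential. If the latter has order $n$ at $y(z_0)$, and $y$ has local degree $m$ at $z_0$, then $dk^2$ has order $m(n+2)-2$ at $z_0$.

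Now $dk^2$ has order $-4$ at infinity and order at least $-1$ elsewhere. At infinity we get $m(n+2)=-2$, so $m\le2$ and $n\le-3$. At any other preimage of $y(\infty)$ the order of $dk^2$ would be at most $-3$. There is therefore no other preimage, and $\deg y=m\le2$.

For NLS, $f_1$ has a simple pole at infinity, so $m=1$ and $\C(f_1,f_2)=\C(z)$. For mKdV, the involution $(z,w)\mapsto(-z,(-1)^{g+1}w)$ changes the signs of $\kappa$ and $\gamma$. Then $f_1$ and $f_2$ are even, and $\C(f_1,f_2)=\C(z^2)$. Thus $z$, respectively $z^2$, is a rational function of $f_1,f_2$. Its coefficients can be taken real, since those of $f_1,f_2$ are real.

Suppose that $\gamma=0$ on an arc of $\Sigma$. Along it $dk$ and $d\omega$ are real, so $f_1$ and $f_2$ are real. Then $z$, respectively $z^2$, is real on the arc. This is impossible for NLS, and for mKdV it forces the arc to lie in $i\R$. Since an arc ends at each root of $P$ in $\C^+$, the condition $\gamma|_\Sigma=0$ implies stability.

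Conversely, let $p$ be stable. The involution $\tau(z,w)=(-\bar z,(-1)^{g+1}\bar w)$ preserves $\kappa$ and $\gamma$, and $\ell_N(\tau\bz)=\overline{\ell_N(\bz)}$. Over the set
\[
\Sigma'=\{iy:\ y>0,\ (-1)^{g+1}P(iy)\le0\}
\]
we have $\tau\bz=\bz^*$, so $\kappa=\gamma=0$ there. All roots of $P$ in $\C^+$ are endpoints of $\Sigma'$, so the branch $w\sim z^{g+1}$ is single-valued on $\C^+\setminus\Sigma'$. On that branch $\kappa>0$ by the maximum principle. Hence $\Sigma=\Sigma'$, which gives $\gamma|_\Sigma=0$ and (i).

For (ii), near a zero of $\kappa$ write $k=s^m$ in a local parameter $s$. As $\Im\omega$ vanishes on all rays where $s^m$ is real, $\omega$ is a power series in $k$ with real coefficients. So $\Im\omega/\Im k$ is continuous and equals $d\omega/dk$ where $k$ is real.
\end{proof}

\subsection{The Jost functions}\label{sec:jost}
Let $q$ solve the Cauchy problem on $[0,t_*)$, with $q-p\in C([0,t_*);\cS)$. Write $F^p(x,y)=F^p(z;x,t)F^p(z;y,t)^{-1}$. For $z\in\cD$ define $\psi^-$ by
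\begin{equation}\label{volt}
\psi^-(z;x,t)=\psi^p(\bz;x,t)+\int_{-\infty}^xF^p(x,y)\,(Q-Q^p)(y,t)\,\psi^-(z;y,t)\,dy .
\end{equation}
Define $\psi^+$ by the same equation with $\bz^*$ and $+\infty$ in place of $\bz$ and $-\infty$. Put
\[
W(z)=\det(\psi^-,\psi^+),\qquad K=(\psi^-,\psi^+)\,\sigma_3\,(\psi^-,\psi^+)^{-1}.
\]
The zeros of $W$ in $\cD$ are the \emph{eigenvalues}, and its real zeros are the \emph{spectral singularities}.

The radius $\rho$ will always be so large that $\Sigma\subset\{|z|<\rho/2\}$. We call a solution \emph{$\rho$-regular} if \eqref{lax} has a solution $\Psi$ with $\det\Psi=1$, holomorphic in $\Omega_\rho$ and continuous on its closure, such that for each $(x,t)$
\begin{equation}\label{reg}
\Psi e^{i\theta\sigma_3}=I+\frac1{2iz}\begin{pmatrix}*&q\\ \bar q&*\end{pmatrix}+O(z^{-2}),\qquad z\to\infty\text{ in }\overline{\Omega_\rho}.
\end{equation}
Its \emph{Weyl functions} are $m_-=\Psi_{21}/\Psi_{11}$ and $m_+=\Psi_{12}/\Psi_{22}$.

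\begin{proposition}\label{prop:jost}
\hfill
\begin{itemize}
\item[(i)] The functions $\psi^\pm$ are nonzero solutions of \eqref{lax}, holomorphic in $\cD$. They are smooth up to $\R$ and up to each side of $\Sigma$, in the local parameters of $\cR$. If $v$ has compact support, they continue holomorphically through regular points of $\Sigma$ from either side.
\item[(ii)] There are $\rho$ and $C$, depending only on $p$ and a bound for $\|v\|_{W^{3,1}}$, such that $q$ is $\rho$-regular. The matrix $\Psi$ is $(\psi^-,\psi^+)$ times a diagonal matrix that depends only on $z$ and is bounded with bounded inverse. At $t=0$, for all $x\in\R$ and $z\in\overline{\Omega_\rho}$,
\begin{equation}\label{weyl}
|m_\pm|\le\frac14,\qquad \Big|m_+-\frac{q}{2iz}\Big|+\Big|m_--\frac{\bar q}{2iz}\Big|\le\frac C{|z|^2}.
\end{equation}
For two such data $v,v'$, these Weyl functions differ by at most $C\|v-v'\|_{L^1}$.
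\item[(iii)] For each $(x,t)$ there is an asymptotic expansion $K\sim\sigma_3+\sum_{j\ge1}K_jz^{-j}$ in $\overline{\Omega_\rho}$. The $K_j$ are Hermitian, and $(K_{j+1})_{12}$ is a nonzero constant times $\partial_x^jq$ plus a polynomial in lower derivatives of $q,\bar q$.
\end{itemize}
\end{proposition}

\begin{proof}
This is the standard analysis of Volterra equations; compare \cite[Section 2.3]{FLY}. We give the bounds on which it rests.

For bounded $z$, Lemma~\ref{lem:floq} gives $\|F^p(x,y)\|\le C|w|^{-1}e^{|\kappa||x-y|}$. The maximum principle on discs of radius comparable to $(1+|x-y|)^{-2}$ about the roots of $P$ improves this to
\[
\|F^p(x,y)\|\le C(1+|x-y|)\,e^{|\kappa||x-y|}.
\]
Hence, for $y\le x$, the kernel $F^p(x,y)e^{ik(x-y)}$ is $O(1+|x-y|)$ within distance $(1+|x-y|)^{-1}$ of $\{\kappa\ge0\}\subset\cR$. By Cauchy's estimates, its derivatives in the local parameter grow polynomially in $|x-y|$ on $\{\kappa\ge0\}$. The Neumann series for \eqref{volt} and its derivatives therefore converge. The function $(\partial_t-V)\psi^-$ solves the $x$-equation and is $o(e^{\kappa x})$ at $-\infty$, so it vanishes. If $v$ has compact support, then at $t=0$ the integral is over a finite interval, and the sign of $\kappa$ is irrelevant. The function $\psi^+$ is treated in the same way. This proves (i).

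For large $z$, Lemma~\ref{lem:floq} shows that the normalized Floquet solutions form a matrix $M^pe^{-i(kx+\omega t)\sigma_3}$. Here $M^p=I+O(z^{-1})$ is holomorphic at infinity and uniformly bounded with its $x$-derivatives. Up to a factor depending only on $z$, we have $\psi^-=e^{-i(kx+\omega t)}M^p\mu$, where
\[
\mu(x)=\binom10+\int_{-\infty}^x\begin{pmatrix}1&0\\0&e^{2ik(x-y)}\end{pmatrix}B(y)\mu(y)\,dy,\qquad B=(M^p)^{-1}(Q-Q^p)M^p .
\]
Since $\Im k\ge0$, the solution is bounded and Lipschitz in $q-p\in L^1$. The diagonal of $B$ is $O(z^{-1})$, and repeated integration by parts in the second component gives an expansion in powers of $z^{-1}$. Its first terms, and the fact that $W$ does not depend on $t$, give (ii). The expansion of $K$ is the unique formal solution $\sigma_3+O(z^{-1})$ of $K_x=[U,K]$, $K^2=I$. The resulting recursion and the symmetry $K\mapsto K(\bar z)^*$ give (iii).
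\end{proof}

\subsection{Darboux transformations}\label{sec:darboux}
We recall some classical facts \cite{MS,TU}. Let $\eta\ne0$ solve \eqref{lax} at $z_1\in\C^+$, and let $\Pi=\eta\eta^*/\|\eta\|^2$. The \emph{Darboux step}
\begin{equation}\label{step}
D(z)=z-z_1\Pi-\bar z_1(I-\Pi),\qquad \tilde q=q+4(\Im z_1)\,\Pi_{12},
\end{equation}
maps solutions of \eqref{lax} for $q$ to solutions for $\tilde q$. The step with $\eta^\dagger/\|\eta\|^2$, which is a solution for $\tilde q$ at $z_1$, is its inverse. For $z\in\overline{\C^+}$ with $|z|\ge2|z_1|$,
\begin{equation}\label{Dnorm}
\log\frac{\|D(z)\|}{|\det D(z)|^{1/2}}=\frac12\log\Big|\frac{z-\bar z_1}{z-z_1}\Big|\le C\,\frac{\Im z_1\,\Im z}{|z|^2}.
\end{equation}

Let $z_1,\dots,z_n\in\C^+$ be distinct, and let $\eta_j\neq0$ be a solution for $q$ at $z_j$. Performing $n$ steps produces the unique monic matrix polynomial $D$ of degree $n$ with
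\[
D(z_j)\eta_j=0,\qquad D(\bar z_j)\eta_j^\dagger=0,\qquad j=1,\dots,n .
\]
It does not depend on the order of the steps, and $\det D=\prod_j(z-z_j)(z-\bar z_j)$. At each $(x,t)$ it is a smooth function of the lines $\C\eta_j(x,t)$. The inverse transformation has the matrix $\adj D$, and its lines are the ranges of the rank one matrices $D(z_j)$.

In the mKdV case, we call the data \emph{symmetric} if they are invariant under $(z_j,\C\eta_j)\mapsto(-\bar z_j,\C\bar\eta_j)$. By uniqueness of $D$, symmetric data take real potentials to real potentials.

\section{Estimates for large spectral parameter}\label{sec3}

\subsection{A maximum principle}
As in the robust scattering transform of Bilman and Miller \cite{BiM}, we use the transfer matrix inside a large circle and the Jost functions outside it.

\begin{lemma}\label{lem:two}
Let $E_0$ be entire, $SL_2(\C)$-valued and unitary on $\R$. Let $E$ be $SL_2(\C)$-valued, holomorphic in $\Omega_\rho$, and bounded and continuous on its closure. Suppose that
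\[
\big|\log\|E\|-\log\|E_0\|\big|\le\beta\ \text{ for }z\in\overline{\Omega_\rho},\ |z|\le2\rho,\qquad \log\|E\|\le\beta\ \text{ on }\overline{\Omega_\rho}\cap\R .
\]
Then $\log\|E\|\le C\beta$ in $\Omega_\rho$, with an absolute constant $C$. If moreover
$E=I+\frac1{2iz}\left(\begin{smallmatrix}*&d\\ \bar d&*\end{smallmatrix}\right)+O(z^{-2})$, then
\begin{equation}\label{amp}
|d|\le C\rho\beta+\int_{\R\setminus[-\rho,\rho]}\log\|E(s)\|\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $a$ be the maximum of $\log\|E_0\|$ on the upper semicircle $|z|=2\rho$. This function is subharmonic and vanishes on $\R$. So it is at most $\vartheta a$ on the upper semicircle $|z|=\rho$, with an absolute $\vartheta<1$. Then $\log\|E\|\le\vartheta a+\beta$ on $\partial\Omega_\rho$, and hence in $\Omega_\rho$. It follows that $a\le\vartheta a+2\beta$, which proves the first claim.

The Hermitian part of $y(E(iy)-I)$ tends to a traceless matrix with $(1,2)$ entry $-d/2$. Hence $\liminf_{y\to\infty}y\log\|E(iy)\|\ge|d|/2$. The map $\zeta=z+\rho^2/z$ takes $\Omega_\rho$ onto $\C^+$. Poisson's inequality bounds the same limit by $\pi^{-1}\int_\R\log\|E\|\,d\zeta$, and \eqref{amp} follows.
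\end{proof}

\subsection{Global existence}
Consider a $\rho$-regular solution whose Weyl functions at the base point $(x_0,0)$ satisfy $|m_\pm|\le1/2$. With these values of $m_\pm$, put
\begin{equation}\label{M}
M_0=\frac1{\sqrt{1-m_+m_-}}\begin{pmatrix}1&m_+\\m_-&1\end{pmatrix},\qquad M=F\,M_0\,e^{i\theta(z;x-x_0,t)\sigma_3}.
\end{equation}
Then $M$ differs from $\Psi e^{i\theta\sigma_3}$ by a diagonal factor, and it has an expansion of the form \eqref{reg}.

\begin{proposition}\label{prop:gwp}
For $v\in\cS$ the solution is global, and for each $t$ the map $v\mapsto(q-p)(\cdot\,,t)$ is continuous from $\cS$ to $L^2$. With $\Lambda=1+|x-x_0|+t$, and $C$ independent of $x_0,x,t$,
\begin{align}
\log\|M\|&\le C\Lambda\ \text{ in }\Omega_\rho,\qquad \log\|M(s)\|\le Cs^{-2}\ \text{ for real }|s|\ge\rho,\label{Mbound}\\
\log\|F\|&\le C\Lambda\Im z\quad\text{for }z\in\overline{\C^+},\ |z|\le2\rho.\label{Fbound}
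\end{align}
Moreover, there are constants $C_j$ independent of $(x,t)$ such that
\begin{equation}\label{Kj}
\|K_j(x,t)\|\le C_j\Big(1+\sup_{|z|=\rho,\ \Im z\ge0}\|K(z;x,t)\|\Big).
\end{equation}
\end{proposition}

\begin{proof}
The equation for $q-p$ has smooth coefficients with bounded derivatives. The usual energy method with polynomial weights (see \cite{Kato}) gives a unique local solution in $\cS$ that depends continuously on the data. It can be continued as long as $q$ and $q_x$ stay bounded. We work on the interval of existence.

On the real axis $\|M\|=\|M_0\|$. By \eqref{weyl}, $M_0-I$ is anti-Hermitian there up to $O(s^{-2})$, which gives the second bound in \eqref{Mbound}. Lemma~\ref{lem:two} with $E_0=F$, $E=M$ and $\beta=C\Lambda$ gives the first. Then $\log\|F\|\le C\Lambda$ on the upper semicircle $|z|=3\rho$. Since $\log\|F\|=0$ on $\R$, we obtain \eqref{Fbound}.

For real $s$, the norm $\|K(s)-K(s)^*\|$ does not depend on $(x,t)$, because $F(s)$ is unitary. It decays rapidly by Proposition~\ref{prop:jost}(iii). Extend $K$ to the lower half-plane as $K(\bar z)^*$. Cauchy's theorem expresses $K_j$ through the integral of $z^{j-1}K$ over $|z|=\rho$ and the integral of $s^{j-1}(K-K^*)$ over $|s|>\rho$. This proves \eqref{Kj}.

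Finally take $x_0=x$. Since $K=M\sigma_3M^{-1}$, the bounds \eqref{Mbound} and \eqref{Kj} control all $x$-derivatives of $q$, uniformly in $x$, on bounded time intervals. So the solution is global.
\end{proof}

\subsection{Cutting off a Darboux transform}
A Darboux transformation at points of $\Sigma$ does not give a decaying perturbation. The next lemma allows us to cut it off at a distance proportional to the time.

\begin{lemma}\label{lem:cut}
Let $v\in C_c^\infty$, let $q$ be the corresponding solution, and let $\rho$ be as in Proposition~\ref{prop:jost} for the bound $\|v\|_{W^{3,1}}+1$. Fix $A,c>0$. For $T$ in a sequence tending to infinity, let $\tilde q_T$ be obtained from $q$ by a fixed number of Darboux steps at points of $\Sigma$. In the mKdV case assume that $\tilde q_T$ is real. Let $G_T$ be the product of the Darboux matrices, normalized by $\det G_T=1$ and $G_T(\infty)=I$. Suppose that for every $B>0$
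\begin{equation}\label{Gsmall}
\sup\{\|G_T(z;x,0)-I\|:\ |z|\ge\rho,\ |x|\le BT\}=O(e^{-cT}).
\end{equation}
Then there are $v_T\in C_c^\infty$ with $v_T\to v$ in $\cX$ whose solutions $q_T$ satisfy
\[
\sup_{|x|\le AT}|q_T(x,T)-\tilde q_T(x,T)|\to0 .
\]
\end{lemma}

\begin{proof}
Objects belonging to $\tilde q_T$ carry a tilde, and we write $G=G_T$. By \eqref{Dnorm} and \eqref{Fbound} there is $B_0$ such that
\begin{equation}\label{Ftilde}
\log\|\tilde F(z;x,T)\|\le B_0T\Im z\qquad\text{for }z\in\overline{\Omega_\rho},\ |z|\le2\rho,\ |x|\le AT .
\end{equation}
Let $L=2B_0T$. Take a real $\chi\in C_c^\infty(-2,2)$ equal to one on $[-1,1]$, and set
\[
v_T(x)=v(x)+\chi(x/L)\,(\tilde q_T-q)(x,0).
\]
Write $G=I+G_1/z+\cdots$. Then $\tilde Q-Q=i[\sigma_3,G_1]$ and $G_x=[U,G]+(\tilde Q-Q)G$. Using these identities on $|z|=\rho$, we see from \eqref{Gsmall} by induction that every $x$-derivative of $(\tilde q_T-q)(x,0)$ is $O(e^{-cT})$ on $[-2L,2L]$. The weights that define $\cX$ are $e^{o(T)}$ there. Hence $v_T\to v$ in $\cX$.

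Objects belonging to $q_T$ carry a sharp sign. Both $q_T$ and $\tilde q_T$ are $\rho$-regular, the latter with $\tilde\Psi=G\Psi$. Consider their Weyl functions at $t=0$, $|x|\le L$. By Proposition~\ref{prop:jost}(ii) and \eqref{Gsmall}, they differ from those of $q$ by $o(1)$, uniformly in $x$ and $z$. So they are bounded by $1/2$, and $|m_\pm^\sharp-\tilde m_\pm|\le\delta_T\to0$. Since the two potentials agree there, \eqref{weyl} and \eqref{Gsmall} also give $|m^\sharp_\pm-\tilde m_\pm|\le C|z|^{-2}$.

On $[0,L]$ the second columns of $\Psi^\sharp$ and $\tilde\Psi$ solve the same equation, so their determinant is constant. By \eqref{lognorm}, each of their norms decreases at least at the rate $\frac35\Im z$. The sine of the angle between them at $x=0$ is therefore at most $e^{-L\Im z}$ times its value at $x=L$. The first columns behave in the same way on $[-L,0]$. With $x_0=0$ in \eqref{M}, we obtain
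\begin{equation}\label{Cdiff}
\|M_0^\sharp\tilde M_0^{-1}-I\|\le C\min\big(\delta_Te^{-L\Im z},\,|z|^{-2}\big).
\end{equation}

At a point $(x,T)$ with $|x|\le AT$, put
\[
E_0=F^\sharp\tilde F^{-1},\qquad E=M^\sharp\tilde M^{-1}=E_0\,\tilde F\,(M_0^\sharp\tilde M_0^{-1})\,\tilde F^{-1}.
\]
By \eqref{Ftilde} and \eqref{Cdiff}, Lemma~\ref{lem:two} applies with $\beta=C\delta_T$ and $d=q_T-\tilde q_T$. On the real axis, $\log\|E\|\le C\min(\delta_T,s^{-2})$. Hence $|d|\le C\delta_T^{1/2}$.
\end{proof}

\begin{remark}\label{rem:exp}
If $v\in\cS$ and $|v(x)|\le Ce^{-a|x|}$, then $q$ is bounded on $\{|x|\ge Bt\}$ for some $B$. Indeed, let $|x|\ge1$ and compare $q$ with $p$, using the base point $(x,0)$. Replacing $v(y)$ by $\chi(4y/|x|)v(y)$ changes the Weyl functions by $O(e^{-a|x|/4})$. The new datum agrees with $p$ within distance $|x|/2$ of $x$. As in \eqref{Cdiff}, we get $\|M_0(M_0^p)^{-1}-I\|\le Ce^{-c|x|\Im z}$ for $\rho\le|z|\le2\rho$, where $M_0^p$ is the matrix $M_0$ for $p$. By \eqref{Mbound} and \eqref{Fbound}, Lemma~\ref{lem:two} then gives $|q-p|\le C$ when $|x|\ge Bt$. So \eqref{B} fails for every exponentially decaying perturbation.
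\end{remark}

\section{Asymptotic analysis of stable backgrounds}\label{sec4}

In this section $p$ is a stable background for \eqref{mkdv}, and $v\in\cS$ is arbitrary.

\subsection{Bounds that are uniform in space and time}
On $\cD$ define
\[
A^-=\|\psi^-\|e^{-(\kappa x+\gamma t)},\qquad A^+=\|\psi^+\|e^{\kappa x+\gamma t},\qquad \hat w=\frac{w}{(z+i)^{g+1}} .
\]
For fixed $(x,t)$, the functions $A^\pm$ are bounded, continuous up to each side of the boundary, and have subharmonic logarithms. By Proposition~\ref{prop:class}, $A^\pm=\|\psi^\pm\|$ on $\Sigma\cup\R$. On $\R$ these values do not depend on $(x,t)$.

\begin{proposition}\label{prop:unif}
We have $|W|\ge c|w|$ near $\overline\Sigma$. The following bounds hold uniformly in $(x,t)$.
\begin{itemize}
\item[(i)] $A^\pm\le C$ on any set at positive distance from $\Sigma$.
\item[(ii)] $|\hat wA^\pm|^2$ has a harmonic majorant on $\cD$ that is bounded on compact subsets.
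\item[(iii)] $\|K(z)\|\le C/\dist(z,\Sigma\cup\R)$ near $\overline\Sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
For $a\in\C^2$ put $[a]=\Im(\bar a_1a_2)$. For $a,b\in\C^2$ and $y\in\R^2$ we have
\begin{gather}
|\det(a,b)|^2=|\det(a,\bar b)|^2-4[a][b],\label{id1}\\
\Im\big((y^Ta)(y^Tb)\,\overline{\det(a,b)}\big)=|y^Tb|^2[a]-|y^Ta|^2[b].\label{id2}
\end{gather}
To check them, rotate $y$ to the first axis and write $a=a_1(1,m)^T$, $b=b_1(1,m')^T$.

On a band, $U$ and $V$ are real and traceless, so $[\psi^\pm]$ does not depend on $(x,t)$. Letting $x\to\mp\infty$ gives $[\psi^-]=[e(\bz)]$ and $[\psi^+]=[e(\bz^*)]$. By Proposition~\ref{prop:class}(i), these two numbers have opposite signs and their moduli are comparable to $|w|$. So \eqref{id1} gives $|W|\ge c|w|$ on both sides of each band. Near a root of $P$, the function $W$ is $C^1$ on a closed half-disc in the local parameter $s$, and $|s|\asymp|w|$. Thus $W(0)\ne0$ or $W'(0)\ne0$. This proves $|W|\ge c|w|$ near $\overline\Sigma$.

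Introduce the symmetric matrix
\[
\Gamma=\frac{\psi^-(\psi^+)^T+\psi^+(\psi^-)^T}{W},\qquad\text{so that}\qquad K=\Gamma\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
It depends only on the lines $\C\psi^\pm$, and so $\Gamma(-\bar z)=\overline{\Gamma(z)}$. Its jump across a band is therefore $\pm2i\Im\Gamma$. By \eqref{id2}, on one side of a given band the real matrix $\Im\Gamma$ is semidefinite with a fixed sign, and
\begin{equation}\label{pos}
|\tr\Im\Gamma|\ge c\,|w|\,\big(\|\psi^-\|^2+\|\psi^+\|^2\big).
\end{equation}

Surround each band by a thin rectangle in $\overline{\C^+}$ on which $|W|\ge c|w|$. If the band ends at $0$, the lower side of its rectangle lies on $\R$. On that side $\Gamma$ is bounded independently of $(x,t)$. Let $\mathcal C$ be the union of all other sides, and put
\[
\mathcal I=1+\int_\Sigma\big(\|\psi^-\|^2+\|\psi^+\|^2\big)|w|\,|dz|,
\]
where both sides of $\Sigma$ are counted. For fixed $(x,t)$ this is finite, and $\Gamma=O(|w|^{-1})$ is integrable at the endpoints of the bands. Apply Cauchy's theorem to $\tr\Gamma$ in each slit rectangle. Since the jump has a fixed sign, \eqref{pos} gives
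\begin{equation}\label{cauchy}
c(\mathcal I-1)\le\int_\Sigma\|\Im\Gamma\|\,|dz|\le C\Big(1+\sup_{\mathcal C}A^-A^+\Big).
\end{equation}

Let $\mu_z$ be the harmonic measure of $\cD$. For $z$ in a set at positive distance from $\Sigma$ we have $\mu_z(\Sigma)\le\vartheta<1$, and $d\mu_z\le C|w|^{-1}|dz|$ on $\Sigma$. Subharmonicity, the bound on $\R$ and Jensen's inequality give
\begin{equation}\label{jensen}
\log|\hat wA^\pm|^2(z)\le C+\int_\Sigma\log\big(1+|\hat wA^\pm|^2\big)\,d\mu_z\le C+\vartheta\log\mathcal I .
\end{equation}
Using this on $\mathcal C$ in \eqref{cauchy}, we find $\mathcal I\le C\mathcal I^{\vartheta}$. Hence $\mathcal I\le C$.

Now (i) follows from \eqref{jensen}. For (ii) take $\int|\hat wA^\pm|^2d\mu_z$. By \eqref{cauchy}, the jump of $K$ is bounded in $L^1(\Sigma)$, so Cauchy's formula in the rectangles gives (iii).
\end{proof}

Let $Z$ be the set of eigenvalues and spectral singularities. It is bounded by Proposition~\ref{prop:jost}(ii), and it does not accumulate on $\overline\Sigma$. Hence $Z$ is compact, and its accumulation points are real. Since $W\not\equiv0$, the set $Z\cap\R$ has measure zero.

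Proposition~\ref{prop:unif}(i) bounds $K$ on the semicircle $|z|=\rho$. By \eqref{Kj} and Proposition~\ref{prop:jost}(iii),
\begin{equation}\label{bdd}
\sup_{x\in\R,\ t\ge0}|\partial_x^jq(x,t)|<\infty\qquad\text{for all }j\ge0 .
\end{equation}

\subsection{Identification of the limit profiles}

\begin{proposition}\label{prop:limit}
Let $\xi\in[-\infty,\infty]\setminus\fs(Z\cap\R)$ and $u\in\mathcal L_\xi(v)$. Then $u$ is obtained from an element of $\cT$ by finitely many Darboux steps at eigenvalues of speed $\xi$. If there is no such eigenvalue, then $u\in\cT$.
\end{proposition}

\begin{proof}
Let $(x_n,t_n)$ be a sequence that produces $u$. By \eqref{bdd}, the convergence holds in $C^\infty_{\rm loc}$. After passing to a subsequence, $K(z;x_n+x,t_n)$ converges locally uniformly on $(\cD\setminus Z)\times\R$ to a limit $K_\infty$. The matrix $N=wK_\infty$ is traceless and satisfies
\[
N^2=PI,\qquad N_x=[U,N],
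\]
with $U$ formed from $u$. We show that $N$ is rational in $z$. Fix $x$ and absorb it into $x_n$.

Let $z_*\in\overline{\C^+}$ be a point that is not an endpoint of a band. Let $B\subset\cD$ be a small disc centered at $z_*$, or a half-disc if $z_*\in\Sigma\cup\R$. On $B$ put
\[
\theta_n=kx_n+\omega t_n,\qquad \Phi_n^\mp=e^{\pm i\theta_n}\psi^\mp(z;x_n,t_n).
\]
By Proposition~\ref{prop:unif}, $\Phi_n^\pm$ is bounded in $H^2(B)$, and in $H^\infty(B)$ if $z_*\notin\Sigma$. Along a subsequence it converges locally uniformly to a limit $\Phi^\pm$. In the case of a half-disc, the boundary values converge weakly in $L^2_{\rm loc}$ of the diameter. We have $\det(\Phi^-,\Phi^+)=W$ and $K_\infty\Phi^\mp=\pm\Phi^\mp$.

Note that $\Im\theta_n=\kappa\,(x_n-t_n\fs)$. If $\xi>\fs(z_*)$ and $B$ is small, then
\begin{equation}\label{decay}
|e^{2i\theta_n}|\le1\ \text{ for large }n,\qquad e^{2i\theta_n}\to0\quad\text{in }B.
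\end{equation}
If $\xi<\fs(z_*)$, the same holds for $e^{-2i\theta_n}$, and the roles of $\psi^-$ and $\psi^+$ are exchanged below. We write out the first case.

\emph{Step 1: zeros of $W$ with speed different from $\xi$.} Let $z_*\in Z$ satisfy \eqref{decay}. Since $\psi^+\neq0$, we can choose a solution $\eta$ of \eqref{lax} with $\det(\eta,\psi^+)=1$, holomorphic in $B$ and continuous on $\overline B$. Then $\psi^-=W\eta+\beta\psi^+$ with a bounded function $\beta(z)$, and
\[
Y_n:=e^{i\theta_n}\eta(z;x_n,t_n)=W^{-1}\big(\Phi_n^--\beta e^{2i\theta_n}\Phi_n^+\big).
\]
Thus $\|Y_n\|\le C/|W|$ on $\overline B$, while $\|Y_n\|\le C$ on $\overline B\cap\R$ by unitarity. The function $\log|W|$ is integrable with respect to harmonic measure on $\partial B$. Hence $Y_n$ is uniformly bounded near $z_*$. In the limit, $\Phi^-/W$ is bounded near $z_*$, and so is $K_\infty$.

\emph{Step 2: the bands.} Let $z_*\in\Sigma$ satisfy \eqref{decay}. On the diameter of $B$, the solutions $\psi^+$ and $\overline{\psi^+}$ are independent. So $\psi^-=\alpha\overline{\psi^+}+\beta\psi^+$ with continuous functions $\alpha(z),\beta(z)$. Since $\theta_n$ is real there,
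\[
\Phi_n^-=\alpha\overline{\Phi_n^+}+\beta e^{2i\theta_n}\Phi_n^+ .
\]
The sequence $e^{2i\theta_n}\Phi_n^+$ is bounded in $H^2(B)$ and tends to zero in $B$, so its boundary values tend weakly to zero. Hence $\Phi^-=\alpha\overline{\Phi^+}$, which means that $\overline{K_\infty}=-K_\infty$.

Only finitely many points of $\Sigma\cup\R$ have speed $\xi$, so this relation holds almost everywhere on $\Sigma$. Also $K_\infty(-\bar z)=\overline{K_\infty(z)}$. Thus $K_\infty$ changes sign across the bands, as does $w$. Near every interior point of a band, $N$ belongs to $H^1$ on both sides. It therefore continues holomorphically across the open bands.

\emph{Step 3: the real axis.} Here $\psi^-=\alpha(\psi^+)^\dagger+\beta\psi^+$, and the same argument gives $\Phi^-=\alpha(\Phi^+)^\dagger$. The two eigenvectors of $K_\infty$ are orthogonal, so $N$ is Hermitian almost everywhere on $\R$. By Proposition~\ref{prop:unif}(i), Step 1 and the assumption on $\xi$, it is bounded near each real point that is not an endpoint of a band. So it continues across $\R$, away from such an endpoint, by $N(\bar z)=N(z)^*$.

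\emph{Step 4: the remaining singularities.} At an endpoint of a band, $\|N\|^{1/2}$ is locally integrable by Proposition~\ref{prop:unif}(iii). So the isolated singularity is at most a pole. At a root $z_*$ of $P$, the same bound gives $N=O(|z-z_*|^{-1/2})$ along the ray opposite to the band. At $0$, $N$ is bounded along $\R$. These singularities are therefore removable. There are finitely many eigenvalues of speed $\xi$, since an accumulation point would be a spectral singularity of speed $\xi$. At these eigenvalues $N$ has at most poles. Finally, $N=O(z^{g+1})$ at infinity.

Hence $N$ is rational. By $N_x=[U,N]$, its leading coefficient commutes with $\sigma_3$. So this coefficient is $\pm\sigma_3$, and we may assume that it is $\sigma_3$. If $N$ has no finite poles, then $N\in\mathcal N$ and $u\in\cT$.

Suppose that $N$ has a pole of order $m$ at $z_1\in\C^+$. Its leading Laurent coefficient is nilpotent, and the kernel of that coefficient is spanned by a solution $\eta$ of the $x$-equation at $z_1$. Write $N=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$ in the basis $\eta,\eta^\dagger$. Then $b$ has a pole of order $m$, and $a=O((z-z_1)^{1-m})$. Since $bc=P-a^2$, we get $c=O((z-z_1)^{2-m})$. In this basis the matrix \eqref{step} is $D=\operatorname{diag}(z-z_1,z-\bar z_1)$. So $DND^{-1}$ has a pole of order at most $m-1$ at $z_1$, and by symmetry at $\bar z_1$. It has the other properties of $N$, for the transformed potential. After finitely many steps we reach $\cT$, and each step is invertible.
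\end{proof}

\section{Asymptotic analysis of unstable backgrounds}\label{sec5}

In this section $p$ is an unstable background for \eqref{mkdv} or \eqref{nls}. We fix $v\in C_c^\infty$, its solution $q$, and $\rho$ as in Lemma~\ref{lem:cut}.

\subsection{Exponential growth on the spectrum}

\begin{lemma}\label{lem:growth}
For every $\xi\in\R$, with at most one exception, there are $c>0$, a sequence $T\to\infty$, and a nonempty set $S$ of regular points of $\Sigma$ without isolated points, such that
\[
\lim_{T\to\infty}\frac1T\log\|F(z;\xi T,T)\|\ge3c\qquad\text{for all }z\in S .
\]
In the mKdV case, $S$ can be taken inside $i\R$ or inside $\{\Re z>0\}$.
\end{lemma}

\begin{proof}
Let $\phi_0$ be the harmonic function on $\cD$ that vanishes on $\Sigma\cup\R$ and differs from $\gamma$ by a bounded function. Put $\phi=\xi\kappa+\phi_0$. At a regular point of $\Sigma$, let $a_1,a_2$ be the inward normal derivatives of $\phi$ on the two sides. The two normal derivatives of $\kappa$ are equal and positive. So $a_1-a_2$ does not depend on $\xi$, while $a_1+a_2$ is strictly increasing in $\xi$.

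Suppose that $a_1=a_2$ at all regular points. Then the odd extension of $\phi_0$ to the part of $\cR$ over $\C^+$ is harmonic, so it equals $\gamma$. This gives $\gamma|_\Sigma=0$, contrary to Proposition~\ref{prop:class}. Hence there is a regular point $z_0$ at which $|a_1|\ne|a_2|$ for all $\xi$ but one. Fix such a $\xi$, and label the sides so that $|a_1|>|a_2|$.

The functions $h_T=T^{-1}\log\|F(z;\xi T,T)\|$ are nonnegative and subharmonic. By \eqref{Fbound} they are uniformly bounded on $\C^+\cap\{|z|<2\rho\}$. Choose a sequence along which they converge in $L^1$ there to a subharmonic function $h$, and also converge to $h$ almost everywhere on $\Sigma$. We claim that $h>0$ on a subset of $\Sigma$ of positive length.

Suppose not. The functions $T^{-1}\log\|\psi^\mp(z;\xi T,T)\|\mp\phi$ are subharmonic in $\cD$, and each is bounded above. Their boundary values are at most $C/T$ on $\R$ and at most $h_T+C/T$ on $\Sigma$. Harmonic measure on $\Sigma$ is absolutely continuous with respect to arclength, so
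\begin{equation}\label{Hphi}
\limsup_{T\to\infty}\frac1T\log\|\psi^\mp(z;\xi T,T)\|\le\pm\phi(z),\qquad z\in\cD .
\end{equation}
Since $\psi^-,\psi^+$ form a basis off a discrete set, $h\le|\phi|$ almost everywhere.

On the first side of $z_0$, $\phi$ has a fixed sign. Let $\psi$ be the Jost function for which the right side of \eqref{Hphi} equals $-|\phi|$ there. Because $v$ has compact support, $\psi$ continues holomorphically to a disc about $z_0$. The subharmonic functions $T^{-1}\log\|\psi(z;\xi T,T)\|$ are bounded in modulus by $h_T+C/T$ on that disc. Let $H$ be a subsequential limit. Almost everywhere, $|H|\le|\phi|$, and $H\le-|\phi|$ on the first side. The first inequality gives $H(z_0)=0$. The two together bound the mean of $H$ over the disc $|z-z_0|<r$ by
\[
\frac{2r}{3\pi}\,(|a_2|-|a_1|)+O(r^2),
\]
which is negative for small $r$. This contradicts subharmonicity and proves the claim.

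So for some $c>0$ we have $\lim h_T\ge3c$ on a set of regular points of positive length. In the mKdV case $h_T(-\bar z)=h_T(z)$, so this set can be taken inside $i\R$ or inside $\{\Re z>0\}$. Let $S$ consist of the condensation points that belong to it.
\end{proof}

\subsection{Windows with compactness}
We have no uniform bound for $q$. The next lemma finds windows on which a Darboux transform of $q$ lies in a compact set. It is essential that this set does not depend on the number of steps.

\begin{lemma}\label{lem:window}
Fix $\xi\in\R$, $\delta\in(0,1)$ and $J=[-R,R]$. There is a compact set $\mathcal K\subset L^2(J)$ with the following property. For each $n$, all sufficiently large $T$, and every $q'$ obtained from $q$ by $n$ Darboux steps at points of $\Sigma$, there is $X$ such that
\[
|X-\xi T|\le\delta T,\qquad q'(X+\cdot\,,T)|_J\in\mathcal K .
\]
\end{lemma}

\begin{proof}
The constants below do not depend on $n$. Let $A=|\xi|+2$, $|x|\le AT$, $|z|\ge2\rho$ and $\Im z\ge1$. The harmonic measure of the semicircle in $\Omega_\rho$, and the harmonic extension of $s^{-2}$ from the rest of $\partial\Omega_\rho$, are both $O(\Im z/|z|^2)$. So \eqref{Mbound} gives $\log\|M(z;x,T)\|\le CT\Im z/|z|^2$. Let $D$ be the Darboux matrix and $M'=(\det D)^{-1/2}DM$. By \eqref{Dnorm}, for $T\ge n$,
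\begin{equation}\label{Mprime}
\log\|M'(z;x,T)\|\le CT\,\Im z/|z|^2 .
\end{equation}

Let $M_2'$ be the second column of $M'$, and let $\Pi$ be the orthogonal projection onto it. By \eqref{lognorm}, $\partial_x\log\|M_2'\|=2\Im z\;\Pi_{11}$. Since $\det M'=1$, we have $\big|\log\|M_2'\|\big|\le\log\|M'\|$. Thus \eqref{Mprime} implies
\[
\int_{-AT}^{AT}\Pi_{11}(z;x)\,dx\le CT|z|^{-2}.
\]
As $y\to\infty$, $4y^2\Pi_{11}(iy;x)\to|q'(x,T)|^2$. By Fatou's lemma and Fubini's theorem, the function
\[
\Theta(x)=|q'(x,T)|^2+\int_{|s|>2\rho}|s|^{1/2}\,\Pi_{11}(s+i;x)\,ds
\]
has integral at most $CT$ over $[-AT,AT]$. By averaging, there is $X$ with $|X-\xi T|\le\delta T$ such that $\int_{J'}\Theta\le C$, where $J'=[X-R-1,X+R+1]$.

For $z=s+i$, the $x$-equation gives
\[
\partial_x\Pi_{12}=-2is\,\Pi_{12}+q'(1-2\Pi_{11})+2(1-2\Pi_{11})\Pi_{12}.
\]
Let $\chi$ be a fixed smooth function that equals one on $J$ and is supported in $[-R-1,R+1]$. Multiply by $\chi(x-X)e^{2isx}$ and integrate by parts. Since $|\Pi_{12}|$ and $\Pi_{11}$ are at most $\Pi_{11}^{1/2}$,
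\[
\Big|\int\chi(x-X)q'(x,T)e^{2isx}dx\Big|^2\le C\Big(1+\int_{J'}|q'|^2\Big)\int_{J'}\Pi_{11}(s+i;x)\,dx .
\]
Integrating against $|s|^{1/2}$ over $|s|>2\rho$, we see that $\chi\,q'(X+\cdot\,,T)$ lies in a fixed ball of $H^{1/4}(\R)$. Let $\mathcal K$ be the set of restrictions to $J$ of that ball.
\end{proof}

\subsection{Planting a profile}

\begin{proposition}\label{prop:plant}
Let $\Xi\subset\R$ be a nonempty open interval, $J=[-R,R]$, $u\in L^2(J)$ and $\varepsilon>0$. In the mKdV case let $u$ be real. Along some sequence $T\to\infty$ there are $v_T\to v$ in $\cX$ and points $X_T\in T\Xi$ such that the solutions $q_T$ satisfy
\[
\|q_T(X_T+\cdot\,,T)-u\|_{L^2(J)}<\varepsilon .
\]
\end{proposition}

\begin{proof}
Choose $\xi\in\Xi$, $c$, $S$ and a sequence of $T$ by Lemma~\ref{lem:growth}. Choose $\delta\in(0,1)$ with $\delta\rho\le c$ and $[\xi-\delta,\xi+\delta]\subset\Xi$. Let $\mathcal K$ be given by Lemma~\ref{lem:window}; in the mKdV case keep only its real elements. Proposition~\ref{prop:dense} provides distinct points $z_1,\dots,z_n$ such that each element of $\mathcal K$ has a Darboux transform at these points within $\varepsilon/2$ of $u$. In the mKdV case the set of points is invariant under $z\mapsto-\bar z$, and all choices below are made symmetrically. From now on constants may depend on the $z_j$, but not on $T$.

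\emph{Step 1: a first transformation.} For large $T$, choose solutions $\varphi_j$ for $q$ at $z_j$ with
\[
\|\varphi_j(0,0)\|=1,\qquad\|\varphi_j(\xi T,T)\|\ge e^{2cT}.
\]
Let $D$ be the corresponding Darboux matrix and $q'$ the transformed solution. Choose $X=X_T$ for $q'$ by Lemma~\ref{lem:window}. By \eqref{lognorm}, $\|\varphi_j(X,T)\|\ge e^{cT}$. On the other hand, $\|\varphi_j(x,0)\|\asymp1$ for all $x$. This follows from Lemma~\ref{lem:floq}, because $z_j$ is a regular point of $\Sigma$ and $v$ has compact support.

Let $\varphi_j'$ be a second solution for $q$ at $z_j$ with $\det(\varphi_j,\varphi_j')=1$, and put $\eta_j^0=D(z_j)\varphi_j'$. These solutions for $q'$ define the inverse transformation $\adj D$. The matrix $D(z_j)$ has kernel $\C\varphi_j$. Its norm is comparable to one, since the space of lines is compact. Hence $\|\eta_j^0\|\asymp\|\varphi_j\|^{-1}$, and
\begin{equation}\label{eta0}
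\|\eta_j^0(x,0)\|\asymp1\quad(x\in\R),\qquad\|\eta_j^0(X,T)\|\le Ce^{-cT}.
\end{equation}

Let $\zeta_j$ be the solution for $q'$ at $z_j$ that is orthogonal to $\eta_j^0$ at $(0,0)$ and has $\det(\eta_j^0,\zeta_j)=1$. Write $\zeta_j=\alpha\eta_j^0+(\eta_j^0)^\dagger/\|\eta_j^0\|^2$. Since $U+U^*=2\Im z_j\,\sigma_3$, we have $|\alpha_x|\le2\Im z_j/\|\eta_j^0\|^2$. Therefore
\begin{equation}\label{zeta}
\|\zeta_j(x,0)\|\le C(1+|x|),\qquad\|\zeta_j(X,T)\|\ge C^{-1}e^{cT}.
\end{equation}

\emph{Step 2: a second transformation.} Pass to a subsequence along which $q'(X+\cdot\,,T)$ converges in $L^2(J)$ to some $r\in\mathcal K$, and the lines $\C\zeta_j(X,T)$ converge to lines $l_j^\infty$. Choose lines $l_j$ at $x=0$ for which the Darboux transform of $r$ is within $\varepsilon/2$ of $u$. This is an open condition, so we may assume that $l_j\ne l_j^\infty$.

Let $\eta_j$ be a solution for $q'$ at $z_j$ whose value at $(X,T)$ is a unit vector in $l_j$. Let $\tilde D$ be the Darboux matrix for these data, and $\tilde q_T$ the transform of $q'$. By continuity, for large $T$,
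\begin{equation}\label{close}
\|\tilde q_T(X+\cdot\,,T)-u\|_{L^2(J)}<\varepsilon/2 .
\end{equation}

\emph{Step 3: the two transformations almost cancel at $t=0$.} Write $\eta_j=\alpha_j\eta_j^0+\beta_j\zeta_j$ with constants $\alpha_j,\beta_j$. At $(X,T)$, the angle between $\eta_j$ and $\zeta_j$ is bounded below. So \eqref{eta0} and \eqref{zeta} give
\[
|\alpha_j|=|\det(\eta_j,\zeta_j)|\ge C^{-1}e^{cT},\qquad|\beta_j|=|\det(\eta_j^0,\eta_j)|\le Ce^{-cT}.
\]
At $(x,0)$, the angle between $\eta_j$ and $\eta_j^0$ is therefore at most $C(1+|x|)e^{-2cT}$. A Darboux matrix depends smoothly on its lines, so the coefficients of $\tilde D-\adj D$ obey the same bound there. Consequently
\[
G_T=\frac{\tilde DD}{\det D}=\tilde D\,(\adj D)^{-1}
\]
satisfies \eqref{Gsmall}. Lemma~\ref{lem:cut} with $A=|\xi|+2$, together with \eqref{close}, completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:nls}}\label{sec6}

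Global existence for both equations is Proposition~\ref{prop:gwp}.

\medskip\noindent\textbf{Proof of (A).}
The bounds are \eqref{bdd}. The set $\mathcal V=\fs(Z)$ is compact, because $Z$ is compact and $\fs$ is continuous. It has measure zero, because $Z\setminus\R$ is countable, $Z\cap\R$ has measure zero, and $\fs$ is smooth on $\R$. For $\xi\notin\mathcal V$, Proposition~\ref{prop:limit} gives \eqref{A}. If there are no spectral singularities, then $Z$ has no accumulation point and is finite. In that case Proposition~\ref{prop:limit} applies to every $\xi$. \qed

\medskip\noindent\textbf{Proof of (B) for both equations.}
Let $u$ range over a countable dense subset of $L^2_{\rm loc}(\R)$, let $\Xi$ range over the open intervals with rational endpoints, and let $j\in\mathbb N$. Define
\[
\mathcal U(u,\Xi,j)=\Big\{v\in\cX:\ \|q(X+\cdot\,,T)-u\|_{L^2(-j,j)}<\frac1j\ \text{ for some }T>j,\ X\in T\Xi\Big\}.
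\]
This set is open by Proposition~\ref{prop:gwp}. By Proposition~\ref{prop:plant} its closure contains $C_c^\infty$, which is dense in $\cX$. By Baire's theorem, the intersection of all these sets is a dense $G_\delta$ subset of $\cX$.

Let $v$ belong to this intersection, and let $\xi\in\R$ and $u\in L^2_{\rm loc}$ be arbitrary. Choose $u_j\to u$ in the countable set, and intervals $\Xi_j$ that shrink to $\xi$. Since $v\in\mathcal U(u_j,\Xi_j,j)$, we obtain $T_j\to\infty$ and $X_j$ with $X_j/T_j\to\xi$ and $q(X_j+\cdot\,,T_j)\to u$ in $L^2_{\rm loc}$. This is \eqref{B}. Taking for $u$ arbitrarily large constants shows that $q$ is unbounded in every cone. \qed

\appendix
\section{Density of Darboux transforms}\label{app}

Let $J=[-R,R]$. Let $\mathcal H=L^2(J)$, regarded as a real Hilbert space; in the mKdV case it consists of real functions. Formula \eqref{step} defines Darboux steps for $L^2$ potentials on $J$, using only the $x$-equation. We specify the lines at $x=0$. The result depends continuously on the potential, the point and the line.

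The proof below combines the nearest point argument of Bony \cite{Bony} with a finite-interval version of the completeness of squared eigenfunctions \cite{Kaup}. It uses Stechkin's theorem \cite{Ste}: given a nonempty closed subset of a Hilbert space, the points that have a nearest point in it are dense.

\begin{proposition}\label{prop:dense}
Let $S\subset\C^+$ be nonempty and without isolated points. In the mKdV case assume that $S\subset i\R$ or $S\subset\{\Re z>0\}$. Let $\mathcal K\subset\mathcal H$ be compact, $u\in\mathcal H$ and $\varepsilon>0$. Then there is a finite set $S_0\subset S$ such that every element of $\mathcal K$ has a Darboux transform at distance less than $\varepsilon$ from $u$, of the following kind. In the NLS case it uses each point of $S_0$ exactly once. In the mKdV case it uses each point of $S_0\cup(-\overline{S_0})$ exactly once, with symmetric data.
\end{proposition}

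\begin{proof}
By a \emph{move} at $z\in S$ we mean a Darboux step at $z$ in the NLS case, and a transformation with symmetric data at the set $\{z,-\bar z\}$ in the mKdV case. The inverse of a move at $z$ is a move at $z$. A \emph{double move} consists of two consecutive moves at the same point.

\emph{Step 1: orbits under double moves are dense.} Let $\mathcal O$ be the closure of such an orbit. It is invariant under double moves. Suppose that $\mathcal O\ne\mathcal H$. Then some $y\notin\mathcal O$ has a nearest point $r\in\mathcal O$. The vector $f=y-r\ne0$ is orthogonal to the tangent vector of every differentiable curve in $\mathcal O$ that passes through $r$.

Let $\psi\ne0$ be a solution for $r$ at $z\in S$. Apply the step with $\psi$. Its inverse uses $\eta=\psi^\dagger/\|\psi\|^2$. Let $\zeta$ be a second solution for the new potential with $\det(\eta,\zeta)=1$. Replace $\eta$ by $\eta+sa\zeta$, where $s\in\R$ and $a\in\C$. At $s=0$, the derivative of the projection is $(a\eta^\dagger\eta^*+\bar a\eta(\eta^\dagger)^*)/\|\eta\|^4$. Since $\eta^\dagger/\|\eta\|^2=-\psi$, we get a curve through $r$ with tangent vector
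\begin{equation}\label{tangent}
4\Im z\,\big(\overline{a\psi_2^2}-a\psi_1^2\big).
\end{equation}
In the NLS case this curve lies in $\mathcal O$. The same is true in the mKdV case with $z\in i\R$, if $\psi$, $\zeta$ and $a$ are real.

In the remaining case we vary the lines of the inverse move at $z$ and $-\bar z$ symmetrically. The order of the two steps is immaterial, so the variation at $z$ may be made in the last step. It contributes \eqref{tangent} with arbitrary $a$, and the variation at $-\bar z$ contributes the complex conjugate.

In all cases orthogonality to $f$ gives
\begin{equation}\label{orth}
\int_J\big(f\psi_2^2-\bar f\psi_1^2\big)\,dx=0
\end{equation}
for all solutions $\psi$ at all $z\in S$. For imaginary $z$ in the mKdV case, we use here that a quadratic form vanishing on $\R^2$ vanishes on $\C^2$.

Let $F(z;x)$ be the transfer matrix of $r$, and put $B=\left(\begin{smallmatrix}0&f\\ \bar f&0\end{smallmatrix}\right)$. The integrand in \eqref{orth} is $\tr(BY)$, where $Y=\psi\,(\psi_2,-\psi_1)=FY(0)F^{-1}$. The matrices $Y(0)$ span the traceless matrices. So $\int_JF^{-1}BF\,dx=0$ on $S$, and hence for all $z\in\C$. The traceless matrix
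\[
H(z;x)=F(z;x)\Big(\int_{-R}^xF^{-1}BF\,dy\Big)F(z;x)^{-1}
\]
is entire in $z$ and vanishes at both ends of $J$. It solves $H_x=[U,H]+B$, that is,
\begin{gather*}
H_{12}'=-2izH_{12}-2rH_{11}+f,\qquad H_{21}'=2izH_{21}-2\bar rH_{11}+\bar f,\\
H_{11}'=rH_{21}+\bar rH_{12}.
\end{gather*}
Multiply the first two equations by $\overline{H_{12}}$ and $\overline{H_{21}}$, integrate, and take real parts. With $\nu=\|H_{12}\|_{L^2}+\|H_{21}\|_{L^2}$, we obtain
\[
|\Im z|\,\nu\le\|f\|_{L^2}+2\|r\|_{L^2}\|H_{11}\|_{L^\infty},\qquad\|H_{11}\|_{L^\infty}\le\|r\|_{L^2}\,\nu .
\]
Thus $\|H\|_{L^2}=O(|\Im z|^{-1})$ for large $|\Im z|$. In horizontal strips $H$ is bounded, because $\|F\|\le e^{R|\Im z|}$ by \eqref{lognorm}. By Liouville's theorem $H=0$. So $f=0$, which is a contradiction.

\emph{Step 2: one list of points serves all of $\mathcal K$.} By Step 1 and continuity, each element of $\mathcal K$ has a neighborhood that some finite sequence of double moves takes within $\varepsilon/2$ of $u$. Cover $\mathcal K$ by finitely many such neighborhoods, and concatenate their lists of points. A double move at any point can be chosen to be the identity. So every element of $\mathcal K$ is taken within $\varepsilon/2$ of $u$ by moves along the whole list.

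The set $\mathcal K$ and the space of lines are compact. So the result of these moves depends continuously on the points, uniformly in the potential and the lines. As $S$ has no isolated points, we can make the points distinct within $S$ while changing the result by less than $\varepsilon/2$. Successive moves at distinct points form a single Darboux transformation of the required kind.
\end{proof}

\end{document}
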